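\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\OO}{\widetilde{O}}
\newcommand{\TED}{\mathrm{TED}}
\newcommand{\Tab}{\mathrm{Table}}
\newcommand{\Eval}{\mathrm{Evaluate}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\dom}{\mathrm{dom}}

\title{Locally consistent decomposition of forests with applications to tree edit distance sketching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that tree edit distance has short exact sketches. An ordered labeled forest with at most $n$ nodes can be mapped in polynomial time to $\OO(k^2)$ bits, so that the sketches of two forests reveal their tree edit distance whenever it is at most $k$. There is no restriction on depth or degree. To our knowledge, no sketch of size polynomial in $k$ and $\log n$ was known. The construction starts from the split-and-compress decomposition of strings due to Bhattacharya and Kouck\'y. In a forest the resulting blocks interact, and we show that $\OO(k^2)$ bits describe every interaction that matters. We also show that, unlike for strings, the distance cannot be computed in one pass with $o(n)$ memory, even for $k=2$.
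\end{abstract}

\section{Introduction}

Tree edit distance is the standard way of comparing hierarchical data such as XML documents, syntax trees and RNA secondary structures. For ordered labeled forests $F$ and $G$, the distance $\TED(F,G)$ is the least number of node insertions, deletions and relabelings that turn $F$ into $G$~\cite{Tai79}. The children of a deleted node take its place. String edit distance is the special case in which every node is a leaf. The distance can be computed in time $O(n^3)$~\cite{DMRW}, and in time $\OO(n+\mathrm{poly}(k))$ when it is at most $k$~\cite{DGHKSS,DGHKS,KSh}.

In the sketching problem, two parties who share random bits hold $F$ and $G$. Each sends one message to a referee, who must output $\TED(F,G)$ if it is at most $k$. For strings this problem is well studied. Belazzougui and Zhang~\cite{BZ} obtained sketches of size $\OO(k^8)$. The size went down to $\OO(k^3)$~\cite{JNW}, to $\OO(k^2)$~\cite{KPS,BK}, and to $k\cdot 2^{O(\sqrt{\log n\log\log n})}$~\cite{KS}, against a lower bound of $\Omega(k)$~\cite{JNW}. (Throughout, $\OO(\cdot)$ suppresses powers of $\log n$.) For forests we are not aware of any exact sketch of size $\mathrm{poly}(k,\log n)$.

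A forest can be written as a string of parentheses, and then every edit acts on two symbols that may be far apart. As a result, the distance may depend on a part of the string that is identical in $F$ and $G$ and far from all their differences. Neither party knows where that part is. We overcome this by turning a forest into a \emph{table}, a set of entries of the form (key, value, tag) with distinct keys of $O(\log n)$ bits. The referee never reads the tags. Their purpose is to make an entry differ between the two forests when its value is needed. The \emph{difference} of two tables lists, for each table, the keys and values of its entries that are not entries of the other one.

\begin{theorem}[Forest decomposition]\label{t-main1}
Let $1\le k\le n$. There are a randomized algorithm $\Tab$ and a deterministic algorithm $\Eval$, both running in time polynomial in $n$, with the following properties. Let $F$ and $G$ be forests with at most $n$ nodes, and run $\Eval$ on the difference of $\Tab(F)$ and $\Tab(G)$, built with the same randomness.
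\begin{enumerate}
\item The output is always $\infty$ or a number $d$ with $\TED(F,G)\le d\le k$.
\item If $\TED(F,G)\le k$, then with probability at least $9/10$ the difference has $\OO(k^2)$ bits and the output is $\TED(F,G)$.
\end{enumerate}
\end{theorem}

A sketch for Hamming distance recovers the difference of two tables. This gives our main result.

\begin{theorem}[Sketch for tree edit distance]\label{t-main2}
There are a randomized sketching algorithm that maps a forest with at most $n$ nodes to $\OO(k^2)$ bits, and a comparison algorithm, both running in time polynomial in $n$, such that the following holds with probability at least $1-1/n$. Given sketches of $F$ and $G$ made with the same randomness, the comparison returns $\TED(F,G)$ if it is at most $k$, and $\infty$ otherwise.
\end{theorem}

Up to logarithmic factors, this is the size that~\cite{KPS,BK} achieve for strings. Their sketches can also be computed in one pass with little memory. For forests that is impossible.

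\begin{theorem}[No streaming sketch]\label{t-main3}
A randomized algorithm that reads the parenthesis strings of $F$ and then $G$ once from left to right, and decides whether $\TED(F,G)\le2$ with probability $2/3$, needs $\Omega(n)$ bits of memory.
\end{theorem}

We have not optimized the running times or the logarithmic factors. Whether the almost linear size of~\cite{KS} is attainable for forests remains open.

\subsection{Related work}

Garofalakis and Kumar~\cite{GK} used locally consistent parsing to embed trees into $\ell_1$. Their result is approximate, and it concerns a different distance in which a subtree can be moved at unit cost. Approximate reductions from tree edit distance to string edit distance appear in~\cite{AFT,DGHKS2}. Hu, Kociumaka, Nogler and Saha~\cite{HKNS} study approximate, sublinear and dynamic algorithms for the problem. The algorithms of~\cite{DGHKSS,DGHKS,KSh} shrink the common parts of $F$ and $G$, and they find those parts by comparing the two forests. A sketch has to be prepared from one forest alone.

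The closest work to ours is that of Bhattacharya and Kouck\'y~\cite{BK}. They alternate compression with hash-based splitting to cut a string into compressible blocks that respect an unknown alignment. Lemma~\ref{l-pins} is a variant of their theorem. We prove it because we need it for an alignment that is not optimal for the strings. Our proof replaces their coloring by run and pair compression in the style of~\cite{MSU,Jez}.

We borrow three further devices. The use of fingerprints to force the recovery of data comes from~\cite{BK,KS}. Locating recovered data by a tree of counters goes back to~\cite{BZ}. The fact that a string which aligns cheaply with a shift of itself is compressible is used in~\cite{KPS,CKW}.

\subsection{Our techniques}

We first cut the parenthesis string into blocks as in~\cite{BK}, and call the cuts \emph{pins}. With good probability, an optimal mapping between $F$ and $G$ respects all pins. For strings one could now add up the distances of the blocks. In a forest a node may open in block $i$ and close in block $j$, which ties the two blocks together. We call the set of all such nodes a \emph{chord}. Chords may connect all the blocks, and a shift can travel along them through blocks that are equal in $F$ and $G$.

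An exchange argument limits this travel. If an unchanged chord is held in place at one point on each of its two sides, then it can be matched to its copy at no loss. So a shift that passes from one block to another needs a second shift to meet it, coming from a disjoint subtree. By following the smaller subtree each time, we reach an actual change of the forest after $O(\log n)$ such passages. Each change therefore has to reveal only $O(\log n)$ blocks.

One difficulty remains. Inside one block a shift can pass the closing parentheses of up to $k$ chords whose opening parentheses lie in $k$ different blocks. Revealing all of those blocks would give sketches of size $\OO(k^3)$. Instead we summarize each chord separately for each magnitude $\sigma$ of the shift. The size of the summary is proportional to the least cost of shifting the chord by $\sigma$. Along the way of a real shift these costs add up to $O(k)$, so all the summaries together are no larger than a few blocks.

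Section~\ref{s-dec} contains the construction and Section~\ref{s-stream} the lower bound. The parameters are collected in Section~\ref{s-param}.

\section{Notations and preliminaries}

Logarithms are binary. We assume that $n$ is large and that labels have $O(\log n)$ bits. For integers $a$ and $b$, the interval $(a,b)$ consists of the integers strictly between them.

\subsection{Forests and mappings}

The string $P(F)$ is obtained by a depth-first traversal of $F$. It has an opening and a closing parenthesis for each node, and both carry the label of the node.

A \emph{mapping} $M$ is a partial matching between the nodes of $F$ and those of $G$ such that pairing their opening parentheses, and pairing their closing parentheses, preserves the order of positions. Its \emph{cost} is the number of unmatched nodes plus the number of pairs with different labels. The least cost of a mapping is $\TED(F,G)$~\cite{Tai79}. Give a pair \emph{score} $2$ if its labels agree and $1$ otherwise. Then the cost is $|F|+|G|$ minus the total score.

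\subsection{Compression}

A grammar has rules $A\to BC$ and $A\to B^r$ and generates a single string. The Lempel--Ziv (LZ77) encoding has no more phrases than any ordinary grammar for the string has rules~\cite{Ryt}. A power can be replaced by $O(\log n)$ ordinary rules. A substring of a string with a grammar of depth $L$ is a concatenation of $O(L)$ powers of symbols. This gives the following.

\begin{proposition}\label{p-lz}
If a string of length $O(n)$ has a grammar with $S$ rules and depth $O(\log n)$, then the LZ77 encoding of each of its substrings has $\OO(S)$ bits.
\end{proposition}

A \emph{self-matching} of a string $W$ is a strictly increasing partial function $\varphi$ on its positions with $W[\varphi(i)]=W[i]$. Its \emph{defect} is $|W|-|\dom\,\varphi|$.

\begin{proposition}\label{p-self}
If $|W|=O(n)$ and $\varphi$ has defect $t$, then $O((t+1)\log n)$ bits determine $\varphi$ and the symbols at all positions that are not fixed points of $\varphi$.
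\end{proposition}

\begin{proof}
Store $|W|$, the $t$ positions outside the image, and the $t$ positions outside the domain together with their symbols. These determine $\varphi$. The orbit of a position that is not fixed is strictly monotone, so it ends at a stored symbol.
\end{proof}

\subsection{Hamming distance sketch}

\begin{proposition}[\cite{CKP}]\label{p-ham}
Strings of length $m$ over an alphabet of size $m^{O(1)}$ have randomized sketches of $O(B\log m)$ bits with the following property. From two sketches one can decide whether the strings differ in at most $B$ positions, and if so, list these positions with both symbols. The error probability is at most $1/m$, and all algorithms run in polynomial time.
\end{proposition}

\section{Decomposition algorithm}\label{s-dec}

We first place the pins and describe the structure that they induce on one forest. Next we study an optimal mapping between two pinned forests. We then define the summaries and assemble the table.

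\subsection{Algorithm description}

Let $L=2\lceil 8\log 2n\rceil$ and $D=200kL^2$.

\paragraph{Pins.}
Start with the sequence of symbols of $P(F)$. For $\ell=1,\dots,L$ perform two operations.
\begin{description}
\item[Split.] Put a pin on the boundary between adjacent symbols $A,B$ if $H_\ell(A,B)=0$ and no pin is there yet. Here $H_\ell$ is a random function with $D$ values.
\item[Compress.] If $\ell$ is odd, remove every unpinned boundary between equal symbols. If $\ell$ is even, remove every unpinned boundary between $A$ and $B$ with $\chi_\ell(A)=0$ and $\chi_\ell(B)=1$, where $\chi_\ell$ is a random Boolean function. A merged run $A^r$ becomes the new symbol $(\ell,A,r)$, and a merged pair becomes $(\ell,A,B)$.
\end{description}
The random functions are evaluated at polynomially many points, so hash functions of polynomial independence suffice. Finally add a pin at each end. The pins, numbered $0,\dots,s$, cut $P(F)$ into \emph{blocks} $1,\dots,s$. From now on we regard pins as extra symbols of $P(F)$.

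\paragraph{Chords.}
A node is \emph{loose} if both its parentheses lie in one block. Otherwise it is a \emph{spine} node. For $i<j$, the nodes that open in block $i$ and close in block $j$ form a vertical path. If there are any, they constitute the \emph{chord} named $\langle i,j\rangle$. Its \emph{left segment} is the substring from its first to its last opening parenthesis. Its \emph{right segment} is defined in the same way from the closing parentheses.

A \emph{cell} is the possibly empty string between two consecutive symbols that are pins or spine parentheses. Cells are balanced and contain only loose nodes. A cell that is not inside a segment is a \emph{gap}. Thus a block consists of some right segments, innermost first, followed by some left segments, outermost first. Gaps separate these segments from each other and from the two pins. The chords whose right segments lie in a given block form its \emph{right chain}, and the \emph{left chain} is defined likewise.

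A segment is named by its chord and side, and a gap by the pin or segment before it. A cell inside a segment is named by the segment and its index there. The order of all these objects in the string is determined by their names.

\paragraph{Links and turns.}
Each segment has an inner and an outer \emph{end}. Across the gap at each of its four ends, a chord has a \emph{neighbor}, which is a pin or a segment of another chord. We also call that other chord a neighbor. The \emph{parent} of a chord is the chord containing the parent of its outermost node.

A chord has \emph{type L} if its outer left neighbor is a left segment. It has \emph{type R} if its outer right neighbor is a right segment. In both cases this neighbor is its parent. No chord has both types, since a chord and its parent have different names.

If a gap lies between a right segment and a left segment, then the two chords have the same parent, if any, and we call them \emph{siblings}. A chord is \emph{linked} to its parent if it, or a sibling of it, has type L or R. A chord is a \emph{turn} unless it and its parent both have type L or both have type R.

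\paragraph{Signatures.}
The \emph{record} of a chord consists of
\begin{itemize}
\item its name, its two segments and the four adjacent gaps,
\item the names of its four neighbors,
\item the name of the chord it is linked to, if any, and a bit saying whether it is a turn.
\end{itemize}
Let $\Lambda=2\lceil\log n\rceil+2$. The \emph{view} of a turn $c$ is the set of records of all chords from which a path of links with at most $\Lambda$ turns leads to $c$. This includes $c$ itself. The view of any other chord is just its own record. The \emph{signature} of a chord consists of its view and the views of its neighboring chords.

\subsection{Correctness of the decomposition algorithm}

Decompose $F$ and $G$ with the same randomness. A mapping is \emph{pinned} if the two strings have equally many pins and the mapping still preserves order when pin $i$ is paired with pin $i$ for every $i$. A pinned mapping matches spine nodes within chords of the same name, and loose nodes within blocks of the same index.

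\begin{lemma}\label{l-pins}
Let $\TED(F,G)\le k$. With probability at least $9/10$, some optimal mapping is pinned, and every substring of every block has an LZ77 encoding of $\OO(k)$ bits.
\end{lemma}

\begin{proof}
After an odd step, every unpinned boundary separates distinct symbols. The next step pins it or removes it with probability at least $1/4$. So with probability $1-o(1)$, every block ends up as a single symbol.

Fix a step and a starting boundary. The probability that $H_\ell$ is nonzero on the first $\lceil4D\ln 2n\rceil$ distinct adjacent pairs from there on is at most $(2n)^{-4}$. So with probability $1-o(1)$, every final block contains $O(D\log n)$ distinct symbols at each step. It then has a grammar with $O(DL\log n)$ rules and depth $L$, and Proposition~\ref{p-lz} applies.

Fix an optimal mapping. It gives factorizations
\[P(F)=w_0u_1w_1\cdots u_mw_m,\qquad P(G)=w_0v_1w_1\cdots v_mw_m,\]
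where $m\le2k$, $|u_i|,|v_i|\le1$, and the two copies of each $w_i$ are matched symbol by symbol. In each $w_i$ we maintain a \emph{core}, a substring that has the same symbols and the same interior pins in both strings. Initially the core is $w_i$. Call a boundary \emph{exposed} if it is not interior to a core.

The fate of a boundary depends only on its two symbols and on whether it is pinned. Hence the interior boundaries of a core are pinned, removed or kept identically in both strings. After a step, let the new core extend from the first to the last surviving interior boundary, and let it be empty if fewer than two survive. This exposes at most two more boundaries per core. Before step $\ell$, each string therefore has at most $2(m+1)\ell$ exposed boundaries.

The probability that an exposed boundary ever receives a new pin is at most $4(m+1)L^2/D\le0.06$. If none does, all interior pins lie at corresponding places inside the $w_i$, and the mapping is pinned.
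\end{proof}

A chord is \emph{clean} if it occurs in both forests with the same record, and \emph{dirty} otherwise. A gap is clean if it occurs in both forests with the same content and between the same two names. A cell inside a segment is clean if the chord is. All gaps next to a clean chord are clean. A node in a clean gap, or in a segment of a clean chord, has a \emph{twin} at the same place in the other forest.

For the rest of this subsection, assume that the conclusion of Lemma~\ref{l-pins} holds.

\begin{lemma}\label{l-count}
Call a chord \emph{flagged} if it occurs in only one forest or if its two signatures differ. Every dirty chord is flagged, and there are $O(k\log n)$ flagged chords.
\end{lemma}

\begin{proof}
The first claim holds because a signature contains the record. The pinned mapping turns $F$ into $G$ by at most $k$ operations that leave the pins in place. One operation changes the segments, gaps or neighbor names of at most five chords. The link and the turn bit of a chord are determined by the neighbor names of the chord and of its neighbors. So there are $O(k)$ dirty chords.

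If the two views of a chord contain only clean chords, then they are equal, because records specify links and turns. In each forest, a dirty chord lies in at most $\Lambda+1$ views, and a view lies in at most five signatures.
\end{proof}

Among the optimal pinned mappings, fix a mapping $M$ with the largest number of \emph{twin pairs}, that is, nodes matched to their twins. We will use the following \emph{exchange rule}. Let $X$ be a set of nodes of $F$ with set of twins $X'$. Suppose that at most $|X|$ pairs of $M$ touch $X\cup X'$, and that replacing them by the twin pairs of $X$ gives a pinned mapping. The replacement does not lower the score and loses no twin pair. Hence $M$ already matches all of $X$ to its twins.

An offset in a clean cell or segment defines a \emph{point} between two symbols in each string. The point is \emph{respected} if every pair of matched symbols, pins included, lies on the same side of it in both strings. A point next to a symbol that is matched to its twin is respected, and so is an end of a clean gap next to a pin. A clean chord is \emph{rigid} if all nodes in its segments are matched to their twins.

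\begin{lemma}\label{l-rigid}
\begin{enumerate}
\item If a clean cell has a respected point, possibly at one of its ends, then all its nodes are matched to their twins and both its ends are respected.
\item If each segment of a clean chord has a respected end, then the chord is rigid.
\end{enumerate}
\end{lemma}

\begin{proof}
In an order-preserving matching between two sequences, at most $t$ pairs touch the first $t$ elements of either sequence. Indeed, the last such pair uses one of the first $t$ elements on some side, and then so do all earlier pairs. It therefore suffices to cover $X$ by disjoint ordered classes of nodes that $M$ preserves, such that $X$ and $X'$ form initial parts of equal length in each class.

For Part 1, let $X$ be the nodes of the cell. There are three classes: the nodes entirely before the point, those entirely after it, and those enclosing it. Order the first class by the distance of the closing parenthesis from the point. Order the other two by the distance of the opening parenthesis.

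For Part 2, let $X$ be the nodes in the two segments. The spine nodes of the chord form one class. For each of the two respected ends, take as a class the loose nodes of its block that lie on the same side of it as the segment, ordered by distance from that end.

In both parts, the pairs that avoid $X\cup X'$ have no symbol in the cell or in the segments, and they respect the given points. So they are compatible with the twin pairs of $X$, and the exchange rule applies.
\end{proof}

A segment of a clean chord \emph{floats} if neither of its ends is respected. By Lemma~\ref{l-rigid}, a clean chord that is not rigid has a floating segment. Such a chord is \emph{light} if both ends of its other segment are respected, and \emph{heavy} otherwise. Dirty, light and heavy chords are called \emph{live}. Part 1 of the lemma, applied to a gap, gives the following fact.
\begin{quote}
$(*)$ If an end of a clean chord is not respected, then the neighbor at that end is a live chord. If this neighbor is clean, then its end at the same gap is not respected either.
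\end{quote}
The arguments below are symmetric in left and right, so we treat one side only.

\begin{lemma}\label{l-turn}
Every live turn of $F$ is flagged, and so are its neighboring chords.
\end{lemma}

\begin{proof}
Let $|c|$ be the size of the subtree at the outermost node of $c$. We show by induction on $|c|$ that every live chord $c$ of $F$ is reached from a dirty chord by a path of links with at most $2\log|c|+2$ turns. For a turn $c$, this puts a dirty record into its view, and the lemma follows.

The claim is trivial if $c$ is dirty. Otherwise suppose that its right segment floats. Put $c_0=c$. As long as $c_i$ is clean and its right segment floats, let $c_{i+1}$ be its inner right neighbor. By $(*)$ this is a live chord. It has type R and is linked to $c_i$. The process stops at some $c_j$ with $j\ge1$. Among $c_0,\dots,c_j$, only $c_0$ and $c_1$ can be turns. If $c_j$ is dirty, we are done.

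Otherwise the left segment of $c_j$ floats, so its outer left neighbor $v$ is a live chord. As $c_j$ does not have type L, the chord $v$ is its sibling. Hence $v$ is linked to $c_{j-1}$ as well. The subtrees of $v$ and $c_j$ are disjoint, so one of them has size at most $|c|/2$. By induction, that chord is reached by a path with at most $2\log|c|$ turns. Continue this path through $c_{j-1},\dots,c_0$.
\end{proof}

\begin{lemma}\label{l-heavy}
Every heavy chord is flagged.
\end{lemma}

\begin{proof}
Let $c$ be heavy with a floating right segment. By Lemma~\ref{l-turn}, it suffices to find a live turn among $c$ and its neighbors. The inner right neighbor of $c$ is live and has type R, so it is a turn unless $c$ has type R. Assume then that $c$ has type R.

Some left end of $c$ is not respected. If the inner one is not, then the neighbor there is live and has type L, so it is a turn. If the outer one is not, then the neighbor there is a live sibling $v$, which does not have type R. Either $v$ is a turn, or $v$ and the common parent both have type L. In the latter case $c$ is a turn.
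\end{proof}

It remains to treat light chords. A \emph{ladder} is a maximal sequence of consecutive chords of a chain that are light and whose segments in the block of that chain float. Every light chord belongs to a ladder.

\begin{lemma}\label{l-ends}
The chord just inside a ladder belongs to the same chain and is flagged. At the outer end, either the last chord of the ladder or the next chord of the chain is flagged.
\end{lemma}

\begin{proof}
Let the chain be a right chain. By $(*)$, the inner right neighbor of the first chord is live, and it belongs to the chain. If it is clean, then its right segment has an end that is not respected. It is then not light, by maximality of the ladder. So it is dirty or heavy, and hence flagged.

The same argument applies at the outer end if the last chord has type R. Otherwise the inner right neighbor of the last chord is a live turn, and Lemma~\ref{l-turn} applies.
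\end{proof}

The floating segments of a ladder, with the gaps between them, form a substring $Y$ of $P(F)$ and an equal substring $Y'$ of $P(G)$. Each matched pair $z$ of spine nodes of the ladder has one parenthesis in $Y$ and one in $Y'$. Its \emph{displacement} $\delta(z)$ is the offset in $Y'$ minus the offset in $Y$.

\begin{lemma}\label{l-shift}
The displacements in a ladder are all positive or all negative. If $z_1,z_2,z_3$ occur in this order, then $|\delta(z_2)|<|\delta(z_1)|+|\delta(z_3)|$.
\end{lemma}

\begin{proof}
We may assume that the ladder has a matched spine pair. Let $X$ consist of the nodes in $Y$ and in the other segments of the ladder, and let $X'$ be their twins. The other segments have respected ends, and spine nodes are matched within their chords. So only loose nodes of $Y$ or $Y'$ can be matched outside $X\cup X'$. No pair leads from one side of $Y$ to the opposite side of $Y'$, since it would cross the spine pair. The replacement in the exchange rule is therefore valid. As the chords are not rigid, more than $|X|$ pairs touch $X\cup X'$.

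A node of $Y$ matched before $Y'$ and a node of $Y'$ matched before $Y$ would give crossing pairs. After exchanging the roles of $F$ and $G$ if necessary, no node of $Y$ is matched before $Y'$. Let $e$ be the number of nodes of $Y'$ matched before $Y$.

Suppose that some node of $Y'$ is matched after $Y$. Then no node of $Y$ is matched after $Y'$, so every pair touching $X$ also touches $X'$. This allows only $|X|$ pairs, a contradiction. Hence the number of pairs touching $X\cup X'$ is $|X|-t+e$, where $t$ is the number of unmatched nodes of $X$. It follows that $t<e$.

Let $p(z)$ and $q(z)$ count the unmatched parentheses before $z$ in $Y$ and in $Y'$, respectively. Both are nondecreasing in $z$, and
\[\delta(z)=2e+q(z)-p(z).\]
Since $p(z)\le2t<2e$, we have $\delta(z)>q(z)\ge0$. Finally,
\[\delta(z_2)-\delta(z_1)\le q(z_2)\le q(z_3)<\delta(z_3).\qedhere\]
\end{proof}

\subsection{Encoding a segment}\label{s-sum}

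Let $W$ be a segment of a chord. For spine positions $i$ and $i'$ of $W$, let $\dist(i,i')$ be the distance between the other parentheses of these two nodes, which lie in the opposite segment. For $\sigma\ge1$, a \emph{$\sigma$-shift} is a self-matching $\varphi$ of $W$ such that
\begin{itemize}
\item spine positions go to spine positions and loose positions to loose positions, and
\item every spine position $i\in\dom\,\varphi$ satisfies $\varphi(i)>i$ and $\dist(i,\varphi(i))\ge\sigma$.
\end{itemize}
Let $d_\sigma(W)$ be the least defect of a $\sigma$-shift. It is at least $1$, because the last spine position is never in the domain.

We now define the \emph{$\sigma$-summary} of $W$. If $d_\sigma(W)>k$, it is the LZ77 encoding of $W$. Otherwise take an optimal $\sigma$-shift $\varphi$, and let $\psi=\varphi\circ\varphi\circ\varphi\circ\varphi$. This is a $4\sigma$-shift of defect at most $4d_\sigma(W)$. Let $U$ be the set of positions outside its domain or outside its image, so that $|U|\le8d_\sigma(W)$.

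Call an interval $J$ \emph{cheap} if its loose symbols form a nonempty string that has a self-matching without fixed points and with defect at most $6|U\cap J|$. Such a defect is positive, so a cheap interval meets $U$. Choose a minimal family of cheap intervals that covers the union of all cheap intervals. Every position lies in at most two of its members.

The summary consists of the encodings from Proposition~\ref{p-self} for $\psi$, with spine symbols marked, and for the loose symbols of each chosen interval, together with the endpoints of that interval. It has $O(d_\sigma(W)\log n)$ bits. Under the conclusion of Lemma~\ref{l-pins}, a summary thus always has $\OO(\min\{d_\sigma(W),k\})$ bits.

All these self-matchings are found by the usual dynamic program for longest common subsequences, with some pairs forbidden. We break ties deterministically, so the summary depends only on the two segments of the chord.

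No spine position is fixed by $\psi$, so the summary determines all spine positions and their symbols. It also determines every loose symbol that is not fixed by $\psi$ or that lies in a cheap interval. We say that it \emph{reveals} a cell if it determines all symbols of the cell in this way. An LZ77 summary reveals every cell.

Now let $W$ be the segment of a light chord that has both ends respected. Then $M$ induces an increasing partial function between the positions of the two copies of $W$. By Lemma~\ref{l-shift}, this function or its inverse moves every matched spine position to the right. Denote that function by $\mu$.

\begin{lemma}\label{l-summary}
Suppose that all displacements in this light chord have absolute value at most $4\sigma$. Then in every cell of $W$ that the $\sigma$-summary does not reveal, all nodes are matched to their twins.
\end{lemma}

\begin{proof}
If $\mu$ fixes one position of a cell, then it fixes the whole cell, by Lemma~\ref{l-rigid}. So it suffices to show that a position $z$ fixed by $\psi$ and not fixed by $\mu$ lies in a cheap interval.

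Extend $\mu$ by fixing $0$ and $|W|+1$. Call a position an \emph{anchor} if it is fixed by $\mu$, or if it is a spine position in $\dom\,\mu\cap\dom\,\psi$. A spine anchor $i$ satisfies $i<\mu(i)\le\psi(i)$, because $\psi$ is a $4\sigma$-shift. Let $a<z<b$ be the anchors nearest to $z$. Put $b^+=\psi(b)$ if $b$ is a spine anchor, and $b^+=b$ otherwise. Let $J=(a,b^+)$ and $u=|U\cap J|$.

If $a$ is a spine anchor, then $\psi$ maps its domain within $(a,z)$ into $(\psi(a),z)$. Hence in all cases $\mu(a)<z$ and $\mu(a)-a\le|U\cap(a,z)|$. Similarly, if $b$ is a spine anchor, then the image of $\psi$ within $(z,b^+)$ comes from $(z,b)$. Hence in all cases $b^+-b\le|U\cap(z,b^+)|$. Together,
\begin{equation}\label{e-ends}
(\mu(a)-a)+(b^+-b)\le u.
\end{equation}

The intervals $(a,b)$ and $(\mu(a),b)$ consist of spine positions and whole cells, since $\mu$ fixes a cell entirely or not at all. Modify $M$ as follows. Remove all pairs whose parenthesis on the domain side of $\mu$ lies in $(a,b)$. Then match all loose nodes in $(\mu(a),b)$ to their twins. The result is a mapping, because $(\mu(a),b)$ is contained in both $(a,b)$ and $(\mu(a),\mu(b))$.

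Let $(a,b)$ have $\lambda$ loose positions, of which $g$ are matched by $\mu$ to equal symbols. The removed loose pairs have score at most $g+(\lambda-g)/2$. A spine position of $(a,b)$ in $\dom\,\mu$ is not an anchor, so it lies in $U$. The removed spine pairs therefore have score at most $2u$. The added pairs have score at least $\lambda-(\mu(a)-a)$. As $M$ is optimal,
\[\lambda-g\le4u+2(\mu(a)-a).\]

The $g$ equal pairs lie inside $J$. None of them is a fixed point, as $(a,b)$ contains no anchor. They form a self-matching of the loose symbols of $J$ with defect at most $\lambda-g+(b^+-b)$. By~\eqref{e-ends} this is at most $6u$, so $J$ is cheap.
\end{proof}

\subsection{Tree edit distance sketch}

Let $\sigma$ range over the powers of two up to $2n$. In a right chain, the \emph{$\sigma$-weight} of a chord is $d_\sigma$ of its left segment. In a left chain it is $d_\sigma$ of its right segment. The \emph{$\sigma$-window} of a chord $c$ in a chain consists of all chords $c'$ of that chain, $c$ included, such that the chords strictly between $c$ and $c'$ have total $\sigma$-weight at most $2k$.

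$\Tab(F)$ has four kinds of entries. In each case the key names the object described.
\begin{description}
\item[Blocks.] For each block, the value is its LZ77 encoding. The tag lists the signatures of all chords with a segment in the block.
\item[Summaries.] For each chord $c$, each of its two chains and each $\sigma$, the value is the $\sigma$-summary of the segment of $c$ outside the block of that chain. The tag lists the signatures of the chords in the $\sigma$-window of $c$ in that chain.
\item[Chords.] For each chord, the value lists the names of its neighbors. The tag consists of its signature and all its summary entries.
\item[Counters.] Index the chords of a chain by the number of their other block. For each chain and each dyadic interval of length at least two that contains such an index, the value gives the number of spine nodes of the chain indexed by each half of the interval. The tag lists the chord entries of the chords indexed by the interval.
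\end{description}
The table has polynomial size and is computed in polynomial time.

Given two tables, call a block \emph{known} if its block entry is in the difference. Call a chord \emph{open} if its chord entry is. Every flagged chord is open, and both its blocks are known.

A summary entry is in the difference exactly when its window contains a flagged chord. One direction is immediate from the tag. For the other, suppose that the window has no flagged chord. Its chords are then clean, so they have the same weights and neighbors in both forests. The two windows therefore coincide, and so do the two entries.

\begin{lemma}\label{l-size}
Under the conclusion of Lemma~\ref{l-pins}, the difference has $\OO(k^2)$ bits.
\end{lemma}

\begin{proof}
At most $2k$ blocks differ in content. By Lemma~\ref{l-count}, there are thus $O(k\log n)$ known blocks, and each has a value of $\OO(k)$ bits.

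Fix a flagged chord $c'$, one of its chains and a value of $\sigma$. The chords whose windows contain $c'$ are consecutive in the chain. On each side of $c'$ their weights add up to at most $2k$, if we leave out the farthest one. So there are $O(k)$ of them, and their summaries have $\OO(k)$ bits in total. Summing over all choices gives $\OO(k^2)$ bits of summaries and $\OO(k^2)$ open chords.

A counter entry differs only if it involves an open chord. Each open chord accounts for $O(\log n)$ chord and counter entries, of $O(\log n)$ bits each.
\end{proof}

\begin{lemma}\label{l-light}
Under the conclusion of Lemma~\ref{l-pins}, every light chord is open and the block of its floating segment is known. The difference contains a summary of its other segment to which Lemma~\ref{l-summary} applies.
\end{lemma}

\begin{proof}
Let $c$ be light. By Lemma~\ref{l-ends}, the chain of its ladder contains a flagged chord, so that block is known.

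Let $\Delta$ be the largest absolute displacement in $c$, or $1$ if $c$ has no matched spine node. Choose $\sigma$ with $\sigma\le\lceil\Delta/2\rceil<2\sigma$. Then $\Delta<4\sigma$, and every integer below $\sigma$ is less than $\Delta/2$. By Lemma~\ref{l-shift}, on at least one side of $c$ all displacements in the ladder have absolute value at least $\sigma$.

For each chord on that side, its function $\mu$ becomes a $\sigma$-shift once the pairs of unequal symbols are dropped. Only unmatched and relabeled nodes contribute to the defects, and each contributes at most two. So these chords have total $\sigma$-weight at most $2k$. By Lemma~\ref{l-ends}, the $\sigma$-window of $c$ contains a flagged chord.
\end{proof}

\paragraph{Evaluation.}
If some block key occurs in only one table, $\Eval$ returns $\infty$. Otherwise the two strings have equally many pins. Declare the following \emph{units} to be \emph{frozen}:
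\begin{enumerate}
\item all pins,
\item the segments of chords that are not open,
\item the gaps next to such segments, and all gaps in unknown blocks,
\item in each segment of an open chord that lies in an unknown block, the cells not revealed by any summary in the difference.
\end{enumerate}
A chord that is not open, or that has a segment in an unknown block, is not flagged and is therefore clean. An unknown block has the same content in both strings. Hence the frozen units have the same names, contents and order in the two strings. Call all other symbols \emph{free}. The two parentheses of a node are both free or both frozen.

The difference determines the free symbols, as follows. In a known block, the spine parentheses are those that are unmatched within the block. All counter entries involving an open chord are in the difference. They give the number of its spine nodes and the number that precede it in each of its chains. This locates its segments in known blocks, and the gaps next to them.

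Suppose next that an open chord has a segment in an unknown block. The chord is not flagged, so one of its summary entries differs. The chain of that entry contains a flagged chord, so its block is known. The entry therefore summarizes the segment in the unknown block, and it gives all spine symbols of that segment. Finally, by following neighbor names, we find for each free symbol the name of the last frozen unit before it.

Let $\mathcal W$ be the set of these names, collected over both forests. For each name in $\mathcal W$, create a \emph{wall} of $k+1$ consecutive leaves with new distinct labels. Form $F^*$ from the free symbols of $P(F)$ by inserting each wall at the place of its unit. Form $G^*$ in the same way, with the same walls. The names determine the order, so $\Eval$ can build both forests. It computes $\TED(F^*,G^*)$ by the algorithm of~\cite{DMRW}. It returns this number if it is at most $k$, and $\infty$ otherwise.

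\begin{proof}[Proof of Theorem~\ref{t-main1}]
\emph{Part 1.} Consider a mapping between $F^*$ and $G^*$ of cost $d\le k$. In each wall it matches some leaf to its copy.

We claim that two matched free symbols have the same last frozen unit before them. Otherwise the later of the two units would precede one of the symbols and follow the other. Its wall would then be crossed.

Discard the walls and all pairs involving them. This does not raise the cost, since a free node matched to a wall leaf already cost $1$. By the claim, we can then match all frozen nodes to their twins. We obtain a mapping between $F$ and $G$ of cost at most $d$.

\emph{Part 2.} Assume the conclusion of Lemma~\ref{l-pins}. Lemma~\ref{l-size} bounds the size of the difference. We check that $M$ matches all frozen nodes to their twins and respects the ends of all frozen segments and cells.

Live chords are open by Lemmas~\ref{l-count}, \ref{l-heavy} and~\ref{l-light}. So a chord that is not open is rigid, and Lemma~\ref{l-rigid} handles the gaps next to it.

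A chord with a segment in an unknown block is not flagged, so it is rigid or light. In the latter case, this segment is not the floating one, by Lemma~\ref{l-light}. In both cases its ends are respected. Hence Lemma~\ref{l-rigid} handles all gaps in unknown blocks. The frozen cells inside such a segment are handled by rigidity, or by Lemmas~\ref{l-light} and~\ref{l-summary}.

It follows that the pairs of $M$ between free nodes, together with the identity on the walls, form a mapping between $F^*$ and $G^*$ of cost $\TED(F,G)$. By Part 1, the output is exactly $\TED(F,G)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-main2}]
Encode a table as a string of polynomial length, at least $n^2$, whose positions are pairs (key, $i$). For an entry with that key, position (key, $i$) holds the $i$-th bit of the value together with an $O(\log n)$-bit Karp--Rabin fingerprint~\cite{KR} of the whole entry. All other positions are blank.

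With probability at least $1-1/n^2$, distinct entries with the same key get distinct fingerprints. The mismatches between the two encodings then spell out exactly the difference of the tables. Sketch the encoding by Proposition~\ref{p-ham}, with $B=\OO(k^2)$ as in Lemma~\ref{l-size}. To compare two sketches, return $\infty$ if there are more than $B$ mismatches, and run $\Eval$ otherwise.

The final sketch consists of $\lceil\log n\rceil$ independent copies, and the comparison returns the smallest answer. With probability $1-O(\log n/n^2)$, no fingerprint or Hamming sketch fails. In that case no copy returns a number below $\TED(F,G)$ or a finite number above $k$. If $\TED(F,G)\le k$, then the event in Part 2 of Theorem~\ref{t-main1} occurs in some copy, except with probability $10^{-\log n}$.
\end{proof}

\section{Streaming lower bound for tree edit distance}\label{s-stream}

The following example shows that a change among closing parentheses can make the distance depend on an arbitrary unchanged place earlier in the string.

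\begin{proof}[Proof of Theorem~\ref{t-main3}]
In the indexing problem, Alice holds $z\in\{0,1\}^m$ and sends one message to Bob, who holds $i$ and must output $z_i$. This requires $\Omega(m)$ bits~\cite{KNR}.

For $t\le m$, let $A_t,B_t,C_t,E_t$ be groups of three leaves each, with all leaf labels distinct. The nodes written below with square brackets all carry one further label. Put
\[
\alpha_t=\begin{cases}[\,A_t\,[\,B_t\,[&\text{if }z_t=1,\\ [\,[\,[&\text{if }z_t=0,\end{cases}
\qquad \beta_t=C_t\,]\,E_t\,]\,].
\]
Let $P(F)=\alpha_1\cdots\alpha_m\beta_m\cdots\beta_1$. Obtain $P(G)$ by replacing $\beta_i$ with $]\,C_i\,]\,E_i\,]$. Both forests have at most $15m$ nodes.

If $z_i=0$, delete the outermost node of $\alpha_i$ and insert a new innermost one. This turns $F$ into $G$, so $\TED(F,G)\le2$.

Let $z_i=1$, and suppose that a mapping has cost at most $2$. It matches some leaf of each of $A_i,B_i,C_i,E_i$ to its copy. Matched nodes must enclose the same subset of these four leaves. In $F$, one node encloses exactly the leaves from $B_i,C_i,E_i$, and another only the leaf from $C_i$. In $G$, one node encloses exactly the leaves from $B_i,C_i$. None of these three nodes has a possible partner. So the cost is at least $3$, a contradiction.

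Alice can run the streaming algorithm on $P(F)$ and on the prefix $\alpha_1\cdots\alpha_m$ of $P(G)$, and then send its memory. The rest of the input depends only on $i$, so Bob can finish the run and learn $z_i$.
\end{proof}

\section{Table of parameters}\label{s-param}

\begin{center}
\begin{tabular}{|l|c|l|l|}
\hline
Definition & Asymptotics & Meaning & Reference\\
\hline\hline
$L=2\lceil8\log2n\rceil$ & $\log n$ & number of steps & Lemma~\ref{l-pins}\\\hline
$D=200kL^2$ & $k\log^2n$ & inverse probability of a pin & Lemma~\ref{l-pins}\\\hline
$\Lambda=2\lceil\log n\rceil+2$ & $\log n$ & turns allowed in a view & Lemma~\ref{l-turn}\\\hline
$\sigma=1,2,4,\dots$ & $\log n$ values & magnitude of a shift & Section~\ref{s-sum}\\\hline
$B$ & $\OO(k^2)$ & mismatches recovered & Lemma~\ref{l-size}\\\hline
\end{tabular}
\end{center}

\end{document}
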